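# Equations and first-order theories of Aut(Fₙ), Out(Fₙ) and Torelli groups are undecidable

Claude

*Autonomous unpublished manuscript*

**Abstract.** For $n\ge4$, no algorithm decides whether a finite system of equations has a solution in $\mathrm{Aut}(F_n)$ or in $\mathrm{Out}(F_n)$, and the universal theories of these groups are undecidable. For $n\ge3$, their elementary theories are equivalent to true arithmetic. Solvability of equations is also undecidable in the Torelli groups of free groups and of closed surfaces, exactly when the rank or genus is at least three. The method adapts to finite rank Tolstykh's reconstruction of a free group inside its automorphism group.

## 1. Introduction

The *Diophantine problem* (Hilbert's tenth problem) for a group $G$ asks for an algorithm that decides whether a finite system of equations with constants in $G$ has a solution. *Tarski's decision problem* asks whether the elementary theory of $G$ is decidable. Elementary and universal theories are taken in the pure language of groups, without constants. A subset of $G^k$ is *Diophantine* if it is a projection of the solution set of a finite system of equations.

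### Previous results

Tolstykh [T] interpreted set theory in $\mathrm{Aut}(F)$ for $F$ free of *infinite* rank, and deduced that its theory is undecidable and unstable. In finite rank, the closest results I know are these.

* The Diophantine problem is decidable in free groups [Mak], and in the virtually free group $\mathrm{Out}(F_2)$ [DG].
* The conjugacy equation is decidable in $\mathrm{Out}(F_3)$ [DFMT].
* $\mathrm{Out}(F_n)$ and $\mathrm{Aut}(F_n)$ are acylindrically hyperbolic [O, GH]. Hence their positive theories without constants are those of a nonabelian free group [AF].
* The Diophantine problem is undecidable in $\mathrm{GL}_n(\mathbb Z)$ for $n\ge3$ [MS], and in a particular group $F_3\rtimes F_2$ [GL].

The argument for $\mathrm{GL}_n(\mathbb Z)$ uses Heisenberg subgroups. These are unavailable in $\mathrm{Out}(F_n)$, whose solvable subgroups are finitely generated and virtually abelian [BFH]. To my knowledge, both decision problems were open for $\mathrm{Aut}(F_n)$ and $\mathrm{Out}(F_n)$ for every finite $n\ge3$.

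### New results

Let $\Gamma_n$ denote either $\mathrm{Aut}(F_n)$ or $\mathrm{Out}(F_n)$.

**Theorem A.** *Let $n\ge4$.*

1. *Every finite-index subgroup $G\le\Gamma_n$ has undecidable Diophantine problem. More precisely, $G$ has an element $s$ of infinite order such that $\langle s\rangle$ and $\{(s^k,s^l,s^{kl}):k,l\in\mathbb Z\}$ are Diophantine.*
2. *The universal theory of $\Gamma_n$ is undecidable.*

**Theorem B.** *Let $n\ge3$, and let $G\le\Gamma_n$ have finite index. Then $G$ interprets the ring $\mathbb Z$ with parameters, so it is unstable. Its elementary theory is many-one equivalent to that of $(\mathbb Z,+,\cdot)$, so it is undecidable.*

Let $\mathrm{IA}_n\le\mathrm{Aut}(F_n)$ and $\mathrm{IO}_n\le\mathrm{Out}(F_n)$ be the kernels of the natural maps $\pi$ to $\mathrm{GL}_n(\mathbb Z)$. Let $\mathcal I_n$ be the Torelli group of the closed oriented surface of genus $n$.

**Theorem C.** *For $n\ge3$, the Diophantine problem is undecidable in each of $\mathrm{IA}_n$, $\mathrm{IO}_n$ and $\mathcal I_n$.*

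Theorem C is sharp by [Mak], because $\mathrm{IA}_2\cong F_2$, $\mathrm{IO}_2=1$, and $\mathcal I_2$ is free [Me]. I do not settle the Diophantine problem or the universal theory of $\Gamma_3$. I make no claim about $\mathrm{Aut}(F_2)$ or full mapping class groups.

### Method

Tolstykh's key idea is to use centralizers to recover a copy of the free group inside its automorphism group, so that conjugation becomes evaluation of automorphisms. He then stores data in transvections $x\mapsto xy$. Both steps use infinitely many spare basis elements.

Here one spare letter $z$ suffices. We recover the complementary free factor as the group of transvections $z\mapsto zw$. We then store an arbitrarily long orbit of an automorphism $\varphi$ in the single word
$$w=c\,\varphi(c)\cdots\varphi^{l-1}(c).$$
The identity $w\,\varphi^l(c)=c\,\varphi(w)$ certifies the computation of $\varphi^l$, and this yields multiplication. As in [T], involutions are then used to remove the constants.

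Commuting groups of left and right transvections also play a central role in [FP] and [HW]. Obtaining multiplication from commutation and exponent sums goes back to Büchi and Senger [BS]; see also [CG, GL].

## 2. Recovering a free factor

Fix a basis of $F=F_n$, where $n\ge3$. Automorphisms compose as functions, and $\mathrm{Ad}(g)$ is conjugation by $g$. For a basis letter $x$, let $A_x$ be the subgroup generated by the other letters. For $w\in A_x$, define automorphisms fixing $A_x$ pointwise by
$$\rho_{x,w}(x)=xw,\qquad \lambda_{x,w}(x)=w^{-1}x,\qquad \varepsilon_x(x)=x^{-1}.$$

Fix a letter $z$ and omit it from the notation, so that $F=A*\langle z\rangle$. Extend each $\varphi\in\mathrm{Aut}(A)$ to $F$ by fixing $z$. The maps $w\mapsto\rho_w$ and $w\mapsto\lambda_w$ are homomorphisms with commuting images, and
$$\varphi\rho_w\varphi^{-1}=\rho_{\varphi(w)},\qquad \varphi\lambda_w\varphi^{-1}=\lambda_{\varphi(w)},\qquad \varepsilon\lambda_w\varepsilon=\rho_w. \tag{1}$$

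A group of automorphisms that fixes a noncyclic subgroup pointwise injects into $\mathrm{Out}(F)$. In particular, $\lambda(A)\times\rho(A)$ does. We use the same symbols for these automorphisms and their outer classes.

We need the standard fact
$$\langle A,y\rangle=F\quad\Longrightarrow\quad y\in Az^{\pm1}A. \tag{2}$$
To see it, multiply $y$ on both sides by elements of $A$ so that it begins and ends with $z^{\pm1}$. Write $y=gy_0g^{-1}$ without cancellation, with $y_0$ cyclically reduced. Attach to the rose of $A$ a path labelled $g$ that ends in a loop labelled $y_0$. This is a folded Stallings core graph representing $F$. It therefore has one vertex, and $y=z^{\pm1}$.

For $H\le A$, let $\mathrm{Aut}(A)_H$ be the pointwise stabilizer of $H$.

**Lemma 1.** *Let $H\le A$ be noncyclic.*

* *(a) If $X\in\mathrm{Out}(F)$ and $X\lambda(H)X^{-1}\subseteq\lambda(A)$, then $X$ is represented by $\rho_w\varphi$ for some $w\in A$ and $\varphi\in\mathrm{Aut}(A)$.*
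* *(b) The centralizer of $\lambda(H)$ in $\mathrm{Out}(F)$ is the image of $\rho(A)\,\mathrm{Aut}(A)_H$.*
* *(c) The centralizer of $\lambda(H)\cup\mathrm{Ad}(H)$ in $\mathrm{Aut}(F)$ is $\rho(A)\,\mathrm{Aut}(A)_H$.*

*The same statements hold with $\lambda$ and $\rho$ exchanged.*

*Proof.* We first show that the conjugacy classes fixed by all of $\lambda(H)$ are exactly those meeting $A$. Classes meeting $A$ are clearly fixed. Any other class has a cyclically reduced form
$$z^{e_1}g_1\cdots z^{e_k}g_k\qquad(k\ge1,\ e_i=\pm1,\ g_i\in A),$$
unique up to cyclic permutation. Here $g_i\ne1$ whenever $e_i\ne e_{i+1}$, with indices taken modulo $k$.

Applying $\lambda_v$ replaces $g_i$ by $v^{\alpha_i}g_iv^{-\beta_i}$. Here $\alpha_i=1$ if $e_i=-1$, and $\beta_i=1$ if $e_{i+1}=1$; otherwise these exponents are $0$. The new form is again cyclically reduced.

Some $i$ has $(\alpha_i,\beta_i)\ne(0,0)$. For this $i$, the set $\{v^{\alpha_i}g_iv^{-\beta_i}:v\in H\}$ is infinite. In the case $(1,1)$ this holds because $g_i\ne1$ has cyclic centralizer and $H$ is not virtually cyclic. So the set is not contained in $\{g_1,\dots,g_k\}$, and the class is not fixed.

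(a) We have $X\lambda(H)X^{-1}=\lambda(H')$ with $H'$ noncyclic. Hence $X$ preserves the set of conjugacy classes meeting $A$. Let $\xi$ represent $X$. Every element of the finitely generated group $\xi(A)$ fixes a vertex of the Bass–Serre tree of $F$, viewed as an HNN extension of $A$ over the trivial group. So $\xi(A)$ fixes a vertex [Se, I.6.5], and we may choose $\xi$ with $\xi(A)\le A$.

Since $\xi(A)$ is a free factor of $F$, it is a free factor of $A$. The ranks agree, so $\xi(A)=A$. By (2), $\xi(z)=pz^{\pm1}q$ with $p,q\in A$.

If the sign is positive, $\mathrm{Ad}(p^{-1})\xi$ has the form $\rho_w\varphi$. If it is negative, the same argument applied to $\xi\varepsilon$ shows that $X$ is represented by $\rho_w\varphi\varepsilon$. This conjugates $\lambda_v$ to $\rho_{w\varphi(v)w^{-1}}$, which is not in $\lambda(A)$ for $v\ne1$. So the negative sign does not occur.

(b) This follows from (a), because $\rho_w\varphi$ conjugates $\lambda_v$ to $\lambda_{\varphi(v)}$.

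(c) An automorphism commutes with $\mathrm{Ad}(H)$ exactly when it fixes $H$ pointwise. By (b), a centralizing element is $\mathrm{Ad}(g)\rho_w\varphi$ with $\varphi\in\mathrm{Aut}(A)_H$. Thus $g$ centralizes $H$, so $g=1$. The reverse inclusion is clear.

Conjugation by $\varepsilon$ gives the last assertion. ∎

Now let $G\le\Gamma_n$ have finite index. Choose $N\ge1$ with $\gamma^N\in G$ for all $\gamma\in\Gamma_n$. For distinct letters $x,y$, define subgroups of $G$ as follows.

* $\mathcal R_x$ is the centralizer of all $\lambda_{x,x'}^N$, where $x'\ne x$ is a letter. When $\Gamma_n=\mathrm{Aut}(F_n)$, we also require commutation with all $\mathrm{Ad}(x')^N$ for $x'\neq x$.
* $\mathcal R_{x,y}$ is the centralizer in $\mathcal R_x$ of all $\rho_{x',y}^N$, where $x'\ne y$ is a letter.
* $\mathcal L_x$ and $\mathcal L_{x,y}$ are defined by exchanging $\lambda$ and $\rho$.

Each is defined by finitely many equations over $G$.

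**Lemma 2.** *We have*
$$\mathcal R_x=G\cap\{\rho_{x,w}:w\in A_x\},\qquad \mathcal R_{x,y}=G\cap\langle\rho_{x,y}\rangle,\qquad \mathcal L_{x,y}=G\cap\langle\lambda_{x,y}\rangle.$$

*Proof.* Apply Lemma 1 with $z=x$, and with $H$ generated by the $N$th powers of the other letters. Roots are unique in free groups, so $\mathrm{Aut}(A_x)_H=1$. This gives the first equality.

If $\rho_{x,w}$ commutes with $\rho_{x,y}^N$, then $w$ commutes with $y^N$, so $w\in\langle y\rangle$. Conversely, $\rho_{x,y}$ commutes with every $\rho_{x',y}$. This gives the second equality, and the third is symmetric. ∎

## 3. Multiplication by equations

Let $n\ge4$, and fix distinct letters $a,b,c,z$. By Lemma 2 there are $p,q\ge1$ such that
$$\mathcal L_{c,a}=\langle t\rangle,\quad t:c\mapsto a^pc,\qquad\qquad \mathcal R_{c,b}=\langle s\rangle,\quad s:c\mapsto cb^q.$$
The elements $s$ and $t$ commute, and by (1) they normalize $\mathcal R_z$. Put $u=\rho_{z,c}^N\in\mathcal R_z$. Define the Diophantine relation
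$$P(\varphi,\psi):\qquad \exists R\in\mathcal R_z\quad (R\psi)(u\varphi)=(u\varphi)(R\psi).$$

For $\varphi\in\langle s,t\rangle$ and $l\in\mathbb Z$, the element $R=(u\varphi)^l\varphi^{-l}$ lies in $\mathcal R_z$. Moreover, $R\varphi^l$ is a power of $u\varphi$. Therefore
$$P(\varphi,\varphi^l)\ \text{ holds for all }\varphi\in\langle s,t\rangle,\ l\in\mathbb Z. \tag{3}$$

The converse that we need can be checked on matrices. Let $(e_x)$ be the standard basis of $\mathbb Z^n$ and $(e_x^*)$ its dual basis. Put $E_{yx}=e_ye_x^*$. Then
$$\pi(\rho_{x,y})=1+E_{yx},\qquad \pi(\lambda_{x,y})=1-E_{yx}.$$

**Lemma 3.** *Let $v\in\mathbb Z^n$ have $v_z=0$. If $(1+ve_z^*)\,\pi(t^js^m)$ commutes with $\pi(uts^k)$, then $m=jk$.*

*Proof.* Put $\alpha=pe_a+kqe_b$ and $\beta=jpe_a+mqe_b$. The two products of the given matrices send $e_z$ to
$$e_z+v+Ne_c+N\beta\qquad\text{and}\qquad e_z+v+Ne_c+v_c\alpha.$$
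Thus $N\beta=v_c\alpha$. The $a$-coordinate gives $v_c=Nj$, and the $b$-coordinate then gives $m=jk$. ∎

**Proof of Theorem A(1).** For $X,Y,Z\in\mathcal R_{c,b}$, define
$$\mathrm{Mult}(X,Y,Z):\qquad \exists Y'\in\mathcal L_{c,a}\quad P(ts,\,Y'Y)\ \wedge\ P(tX,\,Y'Z). \tag{4}$$

Write $(X,Y,Z)=(s^k,s^l,s^m)$. If $m=kl$, then $Y'=t^l$ is a witness by (3). Conversely, suppose $Y'=t^j$ is a witness. By Lemmas 2 and 3, the first clause gives $l=j$, and the second gives $m=jk$. So (4) defines multiplication of exponents.

Any integer polynomial equation $D=0$ can be effectively rewritten as a system of equations of the forms $k=1$, $k+l=m$ and $kl=m$. Replace these by $X=s$, $XY=Z$ and $\mathrm{Mult}(X,Y,Z)$, with $X,Y,Z$ constrained to lie in $\mathcal R_{c,b}$. This gives a finite system $\Sigma_D$ over $G$ that is solvable exactly when $D$ has an integer zero. The latter is undecidable by the Davis–Putnam–Robinson–Matiyasevich theorem [Mat]. ∎

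## 4. Removing the constants

Number the letters $x_1,\dots,x_n$ and abbreviate to $\rho_{ij}$, $\lambda_{ij}$, $\varepsilon_i$. Let $\Delta=\langle\varepsilon_1,\dots,\varepsilon_n\rangle\cong(\mathbb Z/2)^n$.

**Lemma 4.** *Let $n\ge4$, and let $h:\mathrm{Aut}(F_n)\to\mathrm{GL}_n(\mathbb Z)$ be a homomorphism that is injective on $\Delta$. After composition with an automorphism of $\mathrm{GL}_n(\mathbb Z)$, it agrees with $\pi$ on all $\rho_{ij}$ and $\lambda_{ij}$.*

*Proof.* **Step 1: the involutions.** Diagonalize $h(\Delta)$ over $\mathbb Q$. By faithfulness, the $n$ characters that occur form a basis of the character group of $\Delta$. This basis is invariant under the group $S_n$ that permutes the letters.

Characters correspond to subsets $I\subseteq\{1,\dots,n\}$, and the orbit of $I$ has size $\binom n{|I|}$. So the basis consists of all singletons, or of all their complements. Hence $\mathbb Q^n$ is a direct sum of lines $L_i$ with the following properties:

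* up to an overall sign, $h(\varepsilon_i)$ is $-1$ on $L_i$ and $+1$ on the other lines;
* $h(\sigma)L_i=L_{\sigma(i)}$ for $\sigma\in S_n$.

Choose a generator $f_i$ of $L_i\cap\mathbb Z^n$. For the rest of the proof, write matrices in the rational basis $(f_i)$. Each $h(\sigma)$ is then a signed permutation matrix.

**Step 2: the shape of $R_{ij}=h(\rho_{ij})$.** For $l\ne i,j$, the element $\rho_{ij}$ commutes with $\varepsilon_l$. So $R_{ij}$ preserves each such $L_l$, and it preserves $L_i\oplus L_j$. By (1), for distinct $i,j,k$,
$$\rho_{ij}=\rho_{ik}^{-1}\rho_{kj}\rho_{ik}\rho_{kj}^{-1}. \tag{5}$$
Thus $\det R_{ij}=1$. Choosing $k\notin\{i,j,l\}$ in (5) shows that $R_{ij}$ is the identity on $L_l$.

Write $R_{ij}=1+U$ and $R_{kj}=1+U'$. The matrices $U$ and $U'$ are supported on the blocks $\{i,j\}$ and $\{k,j\}$. They commute, and they are conjugate under the image of the transposition $(i\,k)$. Comparing the entries $(i,k)$, $(i,j)$ and $(j,k)$ of $UU'=U'U$ gives
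$$U_{ij}U_{ji}=U_{ij}U_{jj}=U_{jj}U_{ji}=0.$$

Suppose $U_{ij}=U_{ji}=0$. By $S_n$-symmetry all the $R_{ij}$ are diagonal, so they are trivial by (5). Then $h$ also kills every $\lambda_{ij}=\varepsilon_i\rho_{ij}\varepsilon_i$. These transvections generate $\pi^{-1}(\mathrm{SL}_n(\mathbb Z))$, which contains $\varepsilon_1\varepsilon_2$. This contradicts injectivity on $\Delta$.

So exactly one of $U_{ij}$ and $U_{ji}$ is nonzero. It follows that $U_{jj}=0$, and the determinant gives $U_{ii}=0$. Replacing $h$ at the outset by its inverse transpose exchanges the two cases. We may therefore assume that
$$R_{ij}=1+m_{ij}E_{ji}\qquad\text{for all }i\ne j,$$
where the $m_{ij}$ are nonzero and have a common absolute value.

**Step 3: normalization.** Relation (5) gives $m_{ij}=m_{ik}m_{kj}$. Hence $m_{ij}=\pm1$ and $m_{ij}m_{ji}=1$. Replacing $f_i$ by $m_{1i}f_i$ for $i>1$ makes every $m_{ij}$ equal to $1$. Conjugating by $h(\varepsilon_i)$ then gives $h(\lambda_{ij})=1-E_{ji}$.

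The lattice $\mathbb Z^n$ is invariant under all $E_{ji}$ with $i\ne j$, hence under the projections $E_{ij}E_{ji}$. So $(f_i)$ is a $\mathbb Z$-basis, and the change of basis lies in $\mathrm{GL}_n(\mathbb Z)$. ∎

The groups $\mathrm{IA}_n$ and $\mathrm{IO}_n$ are torsion-free [BT]. Theorem A(2) is therefore a special case of the following statement.

**Proposition 5.** *Let $n\ge4$. Suppose that $\pi$ factors as*
$$\mathrm{Aut}(F_n)\longrightarrow Q\xrightarrow{\ \kappa\ }\mathrm{GL}_n(\mathbb Z),$$
*with $\ker\kappa$ torsion-free. Then the universal theory of $Q$ is undecidable.*

*Proof.* Take the system $\Sigma_D$ for $G=\mathrm{Aut}(F_n)$, with $N=p=q=1$. Fix a finite presentation of $\mathrm{Aut}(F_n)$ on generators $\bar y$. Express the constants of $\Sigma_D$ and the elements of $\Delta$ as words in $\bar y$. Let $\Theta_D$ be the existential sentence, without constants, saying that there are $\bar y$ and $\bar X$ such that:

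* $\bar y$ satisfies the defining relations;
* $\delta(\bar y)\ne1$ for each $\delta\in\Delta\setminus\{1\}$;
* $\Sigma_D(\bar X;\bar y)$ holds.

If $D$ has an integer zero, then $\Sigma_D$ has a solution in $\mathrm{Aut}(F_n)$. The images in $Q$ of this solution and of the generators witness $\Theta_D$.

Conversely, a witness of $\Theta_D$ defines a homomorphism $f:\mathrm{Aut}(F_n)\to Q$ that is injective on $\Delta$. Since $\ker\kappa$ is torsion-free, $\kappa f$ is also injective on $\Delta$. Apply to the witness first $\kappa$, and then the automorphism given by Lemma 4. Discard the equations involving the constants $\mathrm{Ad}(x)$. We obtain a matrix solution of the remaining equations, in which every constant has its standard matrix.

If a matrix $M$ commutes with $E_{yx}$, then $Me_y=M_{xx}e_y$ and $e_x^*M=M_{xx}e_x^*$. So in $\mathrm{GL}_n(\mathbb Z)$, the equations defining $\mathcal R_z$, $\mathcal R_{c,b}$ and $\mathcal L_{c,a}$ force the respective forms
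$$\pm(1+ve_z^*)\ \text{ with }v_z=0,\qquad \pm\pi(s)^k,\qquad \pm\pi(t)^j,$$
with $v$, $k$ and $j$ integral. Give $\pm\pi(s)^k$ the value $k$. Values add under matrix multiplication. Signs do not affect commutation, so by Lemma 3 the equations (4) force values to multiply. Thus $D$ has an integer zero.

Hence the universal sentence $\neg\Theta_D$ holds in $Q$ exactly when $D$ has no integer zero. ∎

## 5. The elementary theory for n ≥ 3

We prove Theorem B using only three letters $b,c,z$. As before, $\mathcal R_{c,b}=\langle s\rangle$, where $s(c)=cb^q$. Let $\sigma_x$ denote the exponent sum in the letter $x$.

**Divisibility.** The subgroup $K=\{w\in A:\rho_w\in G\}$ has finite index in $A=A_z$, and $\mathcal R_z=\rho(K)$. Choose $v\in K$ such that $\sigma_c(v)$ generates the nonzero group $\sigma_c(K)$. We claim that
$$k\mid m\quad\Longleftrightarrow\quad \exists R\in\mathcal R_z:\ Rs^m\text{ commutes with }\rho_vs^k. \tag{6}$$

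If $m=kl$, take $R=(\rho_vs^k)^ls^{-kl}$. Conversely, write $R=\rho_w$ with $w\in K$. By (1), the commutation says that $w\,s^m(v)=v\,s^k(w)$. Applying $\sigma_b$ gives $m\,\sigma_c(v)=k\,\sigma_c(w)$. Since $\sigma_c(v)$ divides $\sigma_c(w)$, we get $k\mid m$.

**Multiplication.** We follow J. Robinson's use of least common multiples [R]. The condition $y=\pm k(k+1)$ is expressed by
$$\forall m\,\bigl(y\mid m\ \leftrightarrow\ (k\mid m\ \wedge\ k+1\mid m)\bigr).$$
Next, $y=k^2$ holds exactly when $y+k=\pm k(k+1)$ and $y-k=\pm k(k-1)$. Indeed, a solution $y\ne k^2$ would equal both $-k^2-2k$ and $-k^2+2k$. This forces $k=y=0$, a contradiction.

Finally, $2kl=(k+l)^2-k^2-l^2$. So by (6), the ring $\mathbb Z$ is definable on $\langle s\rangle$ with parameters, and its addition is the group operation.

**Removing parameters.** Replace the parameters by variables $\bar p$. Let $\mathrm{Adm}(\bar p)$ be the first-order statement that our formulas define an abelian subgroup $B$, together with a multiplication making $B$ an integral domain in which $2\ne0$ and $|B/2B|=2$. The original parameters satisfy this statement.

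Abelian subgroups of $\mathrm{Out}(F_n)$ are finitely generated [BFH]. The same holds for $\mathrm{Aut}(F_n)$, which embeds in $\mathrm{Out}(F_{n+1})$. An admissible ring $B$ has characteristic zero, because odd characteristic would give $B=2B$. Its additive group is therefore free abelian of finite rank. The rank is one because $|B/2B|=2$, so $B\cong\mathbb Z$ as a ring.

For a sentence $\chi$ of arithmetic, let $\chi^{\bar p}$ be its translation. Then
$$\mathbb Z\models\chi\quad\Longleftrightarrow\quad G\models\exists\bar p\,\bigl(\mathrm{Adm}(\bar p)\wedge\chi^{\bar p}\bigr).$$
Conversely, $G$ is finitely generated and has solvable word problem, so it is interpretable in arithmetic without parameters. This proves Theorem B. ∎

## 6. Torelli groups

In these groups we recover a free group together with its commutator subgroup. The encoding in the next lemma is that of [BS, CG].

**Lemma 6.** *Let $M$ be a Diophantine subgroup of a group $G$, and let $r:M\to B$ be a surjective homomorphism onto a nonabelian free group. Suppose that $\ker r$ is Diophantine, and that $r(K)=[B,B]$ for some Diophantine set $K\subseteq M$. Then the Diophantine problem in $G$ is undecidable.*

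*Proof.* By the hypotheses, equations in $B$ and conditions of membership in $[B,B]$ translate into equations over $G$. Let $x,y$ be distinct basis elements of $B$. Define
$$P'(\varphi,\psi):\qquad\exists g\quad g\varphi=\varphi g\ \wedge\ g^{-1}\psi\in[B,B].$$
The element $xy^k$ is primitive, so it generates its centralizer. Hence $P'(xy^k,x^jy^m)$ holds exactly when $m=jk$.

The subgroups $\langle x\rangle$ and $\langle y\rangle$ are centralizers. Thus formula (4), with $P',x,y$ in place of $P,t,s$, defines multiplication of exponents on $\langle y\rangle$. Conclude by [Mat]. Only finitely many constants are used. ∎

### 6.1. The groups IAₙ and IOₙ

For a nonabelian free group $B$, put
$$M(B)=\{(v,w)\in B\times B:\ v^{-1}w\in[B,B]\}.$$
Choose noncommuting $h_1,h_2\in[B,B]$. In $M(B)$, the centralizer of the two elements $(1,h_i)$ is $[B,B]\times1$. The centralizer of the two elements $(h_i,1)$ is $1\times[B,B]$. Apply Lemma 6 with $r$ the second projection. It then suffices to find a Diophantine subgroup isomorphic to some $M(B)$.

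When $B$ is generated by at least two basis letters of $A$, let $H_B\le[B,B]$ be generated by $h_1$, $h_2$ and their conjugates by those letters. An automorphism $\varphi$ that fixes $H_B$ pointwise also fixes $B$ pointwise. Indeed, for each such letter $x$, the element $x^{-1}\varphi(x)$ centralizes both $h_1$ and $h_2$. Note also that $\lambda(H_B)$ and $\rho(H_B)$ are finitely generated and act trivially on homology.

**$\mathrm{IA}_n$ for $n\ge3$.** The centralizer of $\mathrm{Ad}(A)$ in $\mathrm{IA}_n$ consists of the elements fixing $A$ pointwise. By (2), it is
$$\{\lambda_v\rho_w:\ v^{-1}w\in[A,A]\}\cong M(A). \tag{7}$$

**$\mathrm{IO}_n$ for $n\ge4$.** Write $A=B*\langle c\rangle$. By Lemma 1(b), an element centralizing $\lambda(H_B)$ is represented by $\rho_w\varphi$ with $\varphi\in\mathrm{Aut}(A)_B$. It also centralizes $\rho(H_B)$ exactly when $w=1$.

So the centralizer of $\lambda(H_B)\cup\rho(H_B)$ in $\mathrm{IO}_n$ is the isomorphic image of $\mathrm{Aut}(A)_B\cap\mathrm{IA}_n$. By (2) applied to $B*\langle c\rangle$, this group is isomorphic to $M(B)$.

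**$\mathrm{IO}_3$.** By Lemma 1(b), the centralizer of $\rho(H_A)$ in $\mathrm{IO}_3$ is $L=\lambda([A,A])$. Therefore
$$M=\{X\in\mathrm{IO}_3:\ X\lambda(H_A)X^{-1}\subseteq L\}$$
is Diophantine. It contains the group (7).

Conversely, by Lemma 1(a), an element of $M$ is represented by $\rho_w\varphi$, where $w\in[A,A]$ and $\varphi$ acts trivially on the homology of $A$. Since $A$ has rank two, Nielsen's theorem says that $\varphi|_A$ is conjugation by some $v\in A$. The outer class of $\varphi$ is then $\lambda_v\rho_v$. So $M$ equals the group (7).

### 6.2. The groups 𝓘ₙ

We use standard facts from [FM] about Dehn twists, cutting along curves, canonical reduction systems and the Alexander method. We also use Ivanov's purity theorem [Iv, Chapter 1] in the following form.

> A Torelli mapping class that preserves a multicurve preserves each of its curves and each complementary component. Its restriction to a complementary component, viewed as a punctured surface, is trivial or has infinite order.

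Let $S$ be closed of genus $n\ge3$. Choose a four-holed sphere $Y\subset S$ whose complement $Z$ is connected. Then $Z$ has genus $n-3$. The boundary curves $d_1,d_2,d_3$ of $Y$ have independent homology classes $e_1,e_2,e_3$, and $[d_4]=-e_1-e_2-e_3$.

Choose curves $x,y\subset Y$ that meet twice and have classes $e_1+e_2$ and $e_2+e_3$. The mapping classes supported in $Y$ form the group
$$\mathrm{Mod}(Y)=\langle T_{d_1},\dots,T_{d_4}\rangle\times B,\qquad B=\langle T_x,T_y\rangle\cong F_2.$$
The factor $B$ maps isomorphically onto the pure mapping class group of the interior of $Y$.

Let $M$ be the stabilizer of $\partial Y$ in $\mathcal I_n$. By purity, restriction to the interiors of $Y$ and $Z$ gives homomorphisms $r:M\to B$ and $r'$, and $r'$ has torsion-free image.

There are curves $x',y'\subset Z$ homologous to $x,y$. They can be found in a four-holed sphere in $Z$ that has $d_1,d_2,d_3$ among its boundary curves. The elements $T_xT_{x'}^{-1}$ and $T_yT_{y'}^{-1}$ lie in $M$, so $r$ is onto. Put $K=[B,B]$. We check the hypotheses of Lemma 6.

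**Step 1: $\ker r'=K$.** We have $\ker r'=\mathrm{Mod}(Y)\cap\mathcal I_n$. A twist $T_\gamma$ acts on homology as $1+D_\gamma$, where $D_\gamma(h)=\langle h,\gamma\rangle[\gamma]$ for a suitable sign convention. For curves in $Y$, all products $D_\gamma D_{\gamma'}$ vanish. So an element of $\mathrm{Mod}(Y)$ acts as $1+\sum n_\gamma D_\gamma$, where the $n_\gamma$ are its exponent sums in the six generating twists.

These six operators are linearly independent, because the intersection form is nondegenerate and
$$e_1^2,\quad e_2^2,\quad e_3^2,\quad (e_1+e_2+e_3)^2,\quad (e_1+e_2)^2,\quad (e_2+e_3)^2$$
are independent in the symmetric square of $H_1(S;\mathbb Q)$. Hence $\mathrm{Mod}(Y)\cap\mathcal I_n=K$.

**Step 2: $\ker r$ is Diophantine.** Every element of $B$ that is not pseudo-Anosov on $Y$ is conjugate to a power of $T_x$, $T_y$ or $T_xT_y$. So every nontrivial $k\in K$ is pseudo-Anosov on $Y$, and its canonical reduction system in $S$ is $\partial Y$. Canonical reduction systems are natural under conjugation, and $K$ is normal in $M$ by Step 1. Therefore, for any nontrivial $k\in K$,
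$$M=\{X\in\mathcal I_n:\ XkX^{-1}\in K\}. \tag{8}$$

Choose noncommuting $k_1,k_2\in K$. If $X\in\mathcal I_n$ commutes with both, then $X\in M$ by (8), and $r(X)=1$ because $B$ is free. Conversely, elements of $\ker r$ are supported in $Z$, so they commute with $K$. Thus $\ker r$ is the centralizer of $\{k_1,k_2\}$.

**Step 3: $K$ and $M$ are Diophantine.** If $n=3$, then $Z$ is also a four-holed sphere. Step 2, with $Y$ and $Z$ exchanged, shows that $K=\ker r'$ is Diophantine.

If $n\ge4$, choose a curve $\gamma_1$ that bounds a one-holed torus in $Z$. Let $\gamma_2$ be its image under a sufficiently high power of a pseudo-Anosov map of $Z$, so that $\gamma_1$ and $\gamma_2$ fill $Z$. Both curves separate $S$, so their twists lie in $\mathcal I_n$.

An element $X\in\mathcal I_n$ that commutes with both twists fixes both curves. It therefore preserves $Z$, and $r'(X)$ has finite order by the Alexander method. Hence $r'(X)=1$ and $X\in K$. Conversely, $K$ commutes with both twists. So $K$ is their centralizer.

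In both cases $K$ is Diophantine, and then so is $M$ by (8). Lemma 6 applies, and Theorem C is proved. ∎
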